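\documentclass{amsart}

\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{hypo}{Hypothesis}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\HH}{\mathrm{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\Nm}{\mathbf{N}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\QQ}{\mathbb{Q}}
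\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}

\begin{document}

\title[The inverse problem for Hecke algebras]{Universal deformation rings and the inverse problem for Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a finite field of characteristic $p\ge 5$ with more than five elements, and let $W$ be its ring of Witt vectors. Suppose $\rb$ is a semistable modular representation of weight two over $k$ whose image contains $\SL_2(k)$. We determine all rings that occur as the new Hecke algebra of $\rb$ when nice primes are added to the level. By the work of Wiles and Taylor, these rings are reduced complete intersections which are finite and flat over $W$. We show that every local ring of this kind with residue field $k$ occurs. More generally, over any number field, we prove that the only restriction on the Galois deformation rings of such a two-dimensional representation, up to any given finite order, is the count of generators and relations coming from global duality. In particular, for $p\ge 7$, every finite local ring with residue field $\FF_p$ is a Galois deformation ring of an absolutely irreducible two-dimensional representation.
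\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

Let $k$ be a finite field of characteristic $p$, let $W=W(k)$ be its ring of Witt vectors, and let $\CC$ be the category of complete local commutative Noetherian $W$-algebras with residue field $k$. Suppose $\Gamma$ is a profinite group satisfying Mazur's finiteness condition and $V$ is an absolutely irreducible representation of $\Gamma$ over $k$. By \cite{maz}, the deformations of $V$ are classified by a ring $R(\Gamma,V)$ in $\CC$. For finite groups, such rings have been computed one class of blocks at a time, for example for cyclic blocks in \cite{bc} and for dihedral blocks with two simple modules in \cite{bls}. In those cases few rings occur, and they are governed by the defect group. Some of them are not complete intersections, a phenomenon which was found in \cite{bc5} in response to a question of Flach \cite{flach}. Bleher, Chinburg and de Smit \cite{bcds} went on to ask which rings occur when $\Gamma$ and $V$ are arbitrary. Dorobisz \cite{dor} and Eardley and Manoharmayum \cite{em} showed that every ring $B$ in $\CC$ does, by taking $\Gamma=\SL_n(B)$.

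In \cite{bls}, finite groups are studied as a model for Galois groups, and for Galois groups the inverse problem has a different nature. One cannot build the group out of the ring. A number field $F$ and a representation $\rb:G_F\to\GL_2(k)$ are given, and one is only free to choose the primes at which deformations may ramify. The usual choice, due to Ramakrishna \cite{ram99,ram02}, is as follows. Suppose $\det\rb$ is the mod $p$ cyclotomic character, and fix conditions on the deformations at a finite set $S$ of places. A prime $q\notin S$ of norm $\Nm q$ is called \emph{nice} if $\Nm q\not\equiv\pm1 \bmod p$ and $\tr\,\rb(\Frob_q)=1+\Nm q$. For a finite set $Q$ of nice primes, let $R_Q$ be the universal ring for deformations with cyclotomic determinant that satisfy the conditions at $S$, are of Steinberg type at $Q$, and are unramified elsewhere (see Section \ref{s:nice}). For $F=\QQ$ and suitable conditions at $S$, the ring $R_Q$ is a Hecke algebra acting on newforms of weight two (see \cite{kh} and Section \ref{s:hecke}).

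\begin{question}
\label{qu:main}
Let $F$ and $\rb$ be fixed. Which rings in $\CC$ are isomorphic to $R_Q$ for some $Q$? In particular, which rings occur in this way as Hecke algebras?
\end{question}

The theorems of Wiles \cite{wiles} and Taylor and Wiles \cite{tw} imply that the Hecke algebras in Question \ref{qu:main} are complete intersections. In the other direction, Khare, Larsen and Ramakrishna \cite{klr1,klr2} showed how to lift $\rb$ to larger and larger Artinian rings by adding nice primes. This gives large quotients of $R_Q$, but it does not determine $R_Q$. The closest earlier result is due to Khare and Ramakrishna \cite{kr}. They realized a prescribed ramified discrete valuation ring as a weight two deformation ring, by controlling a presentation with one generator and one relation. We know of no earlier result of this kind for rings that need several generators.

We first give a complete answer for Hecke algebras. Fix an embedding of $W$ into $\overline{\ZZ}_p$, and regard newforms as having coefficients in $\overline{\ZZ}_p$. For an integer $N$ prime to $p$, consider the normalized newforms $g$ of weight two on $\Gamma_0(N)$ such that $a_\ell(g)$ reduces to $\tr\,\rb(\Frob_\ell)$ for all primes $\ell\nmid Np$. Let $\TT(N,\rb)$ be the $W$-subalgebra of $\prod_g\overline{\ZZ}_p$ generated by the tuples $(a_\ell(g))_g$ for these $\ell$.

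\begin{thm}
\label{thm:hecke}
Suppose $p\ge5$ and $\#k>5$. Let $\rb:G_\QQ\to\GL_2(k)$ be a modular representation with cyclotomic determinant whose image contains $\SL_2(k)$. Suppose $\rb$ is finite flat at $p$ and unipotent on the inertia groups at all other primes. Let $N_0$ be the product of the primes $\ell\ne p$ at which $\rb$ is ramified. For a finite set $Q$ of nice primes, put $N_Q=N_0\prod_{q\in Q}q$. Then the following statements about a ring $A$ in $\CC$ are equivalent:
\begin{enumerate}
\item[(i)] We have $A\cong\TT(N_Q,\rb)$ for some $Q$.
\item[(ii)] We have $A\cong\TT(N_Q,\rb)$ for infinitely many $Q$.
\item[(iii)] The ring $A$ is a reduced complete intersection which is finite and flat over $W$.
\end{enumerate}
\end{thm}

Thus at these levels the complete intersection theorem of Taylor and Wiles is all that can be said about the ring structure of a Hecke algebra. Elliptic curves provide a suitable $\rb$ over $\FF_p$ for every $p\ge7$, and we obtain the following consequence.

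\begin{cor}
\label{cor:hecke}
Suppose $p\ge7$ and $k=\FF_p$. There exists $\rb:G_\QQ\to\GL_2(\FF_p)$ with the following properties.
\begin{enumerate}
\item[(i)] Every reduced complete intersection in $\CC$ which is finite and flat over $\ZZ_p$ is isomorphic to $\TT(N,\rb)$ for infinitely many squarefree $N$.
\item[(ii)] Every non-empty finite product of finite extensions of $\QQ_p$ is isomorphic to $\TT(N,\rb)[1/p]$ for infinitely many squarefree $N$.
\item[(iii)] Every reduced ring in $\CC$ which is finite and flat over $\ZZ_p$ is isomorphic to the algebra generated by the Hecke eigenvalues of some set of weight two newforms of a common squarefree level.
\end{enumerate}
\end{cor}

Theorem \ref{thm:hecke} is deduced from a result that holds over every number field and does not involve modular forms. The local conditions at $S$ determine an integer $\delta$, which is defined in $(\ref{eq:delta})$ and does not depend on $Q$. In the situation of Theorem \ref{thm:hecke} it is zero. Write $P_r=W[[x_1,\ldots,x_r]]$, and let $\mm$ be the maximal ideal of $P_r$. It is well known that $R_Q$ is a quotient of some $P_r$ by $r+\delta$ elements of $pP_r+\mm^2$ (see Lemma \ref{lem:present}). Our main result is a converse. The precise assumptions are listed in Hypothesis \ref{hyp:main}.

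\begin{thm}
\label{thm:main}
Suppose $p\ge5$, $\#k>5$ and $[F(\mu_p):F]>2$. Let $\rb:G_F\to\GL_2(k)$ have cyclotomic determinant and image containing $\SL_2(k)$, and fix liftable local conditions at $S$. Let $r\ge0$ be such that $s=r+\delta\ge0$, let $f_1,\ldots,f_s$ be arbitrary elements of $pP_r+\mm^2$, and put $A=P_r/(f_1,\ldots,f_s)$. Let $Q_0$ be a finite set of nice primes.
\begin{enumerate}
\item[(i)] For every $n\ge2$ there are a finite set $Q\supseteq Q_0$ of nice primes and elements $g_i\equiv f_i\bmod\mm^n$ such that $R_Q\cong P_r/(g_1,\ldots,g_s)$.
\item[(ii)] Suppose the matrix $(\partial f_i/\partial x_j)$ has rank $s$ at every non-maximal prime ideal of $A$. Then there is a finite set $Q\supseteq Q_0$ of nice primes such that $R_Q\cong A$.
\end{enumerate}
\end{thm}

Part (ii) applies to complete intersections that are smooth over $W$ away from the closed point. It also applies to all finite rings, whether or not they are complete intersections.

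\begin{cor}
\label{cor:finite}
Suppose $p\ge7$ and $k=\FF_p$. There are an elliptic curve $E$ over $\QQ$ and a prime $\ell$ with the following property. Let $F$ be a number field with $r_2$ complex places in which $p$ and $\ell$ split completely. Let $\rb$ be the representation of $G_F$ on $E[p]$, with the finite flat condition above $p$ and the minimal condition above $\ell$. Then a finite ring in $\CC$ is isomorphic to some $R_Q$ if and only if it is a quotient of some $P_r$ by $r+r_2$ elements. In particular, every finite ring in $\CC$ occurs for a suitable $F$.
\end{cor}

The proof of Theorem \ref{thm:main} has three steps. First we find $Q$ such that $R_Q$ agrees with $P_r$ modulo $\mm^n$. For this we use the doubling method of \cite{klr1,klr2} and Ramakrishna's method for shrinking Selmer groups. Then we impose the equations $f_1,\ldots,f_s$ one at a time, using one prime for each. This is the new step. A nice prime imposes an equation that we can choose, but it also relaxes one of the equations already present. We show that as long as fewer than $s$ equations have been imposed, the prime can be chosen so that nothing is relaxed modulo $\mm^n$. Finally we pass from an approximation to an isomorphism. This last step plays the role that the stability of roots of polynomials plays in the one-variable case of \cite{kr}.

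Here is an outline of the sections that follow. In Section \ref{s:prelim}, we fix our conventions on deformations and state the duality theorems we need. In Section \ref{s:nice}, we discuss nice primes, images of lifts, and obstructions. In Section \ref{s:lifts}, we lift $\rb$ to an arbitrary Artinian ring. In Section \ref{s:relations}, we prove Theorem \ref{thm:main}. In Section \ref{s:hecke}, we prove Theorem \ref{thm:hecke} and Corollaries \ref{cor:hecke} and \ref{cor:finite}. Section \ref{s:background} contains the commutative algebra that is needed for part (ii) of Theorem \ref{thm:main}.

\section{Preliminaries}
\label{s:prelim}

Suppose $p\ge5$ and $\#k>5$. For $B$ in $\CC$, let $\mm_B$ be its maximal ideal. We call $\mm_B/(\mm_B^2+pB)$ the cotangent space of $B$. A morphism in $\CC$ is surjective if and only if it is surjective on cotangent spaces. A \emph{small extension} is a surjection of Artinian rings in $\CC$ whose kernel is isomorphic to $k$.

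Let $F$ be a number field, let $G_v\subset G_F$ be a decomposition group at the place $v$, and let $\chi:G_F\to\ZZ_p^*$ be the cyclotomic character. Frobenius elements are arithmetic, so that $\chi(\Frob_q)=\Nm q$. Let $\rb:G_F\to\GL_2(k)$ be continuous with determinant $\chi \bmod p$. Let $M$ be the space of trace zero matrices over $k$, on which $G_F$ acts by conjugation via $\rb$. Let $M'=M(1)$, which we identify with the Cartier dual of $M$ by the trace form.

A \emph{lift} over $B$ is a continuous homomorphism $\rho$ from $G_F$ (resp. $G_v$) to $\GL_2(B)$ which reduces to $\rb$ and has determinant $\chi$. Two lifts are \emph{equivalent} if they are conjugate by a matrix congruent to $1$ modulo $\mm_B$, and a deformation is an equivalence class of lifts. Suppose $C\to B$ is a surjection whose kernel $I$ is killed by $\mm_C$. If $\rho_1,\rho_2$ are lifts over $C$ with the same reduction to $B$, then $\rho_1=(1+f)\rho_2$ for a cocycle $f$ with values in $M\otimes_kI$. We denote the class of $f$ by $[\rho_1-\rho_2]$. If this class is zero, then $\rho_1$ and $\rho_2$ are equivalent.

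A \emph{local condition} $\DD_v$ at a finite place $v$ is a subfunctor of the functor of lifts of $\rb|_{G_v}$ which is stable under equivalence and is represented by a quotient in $\CC$ of the universal lifting ring. It is \emph{liftable} if $\DD_v(C)\to\DD_v(B)$ is surjective for every small extension $C\to B$. Its points over $k[\epsilon]/(\epsilon^2)$ define a subspace $L_v\subseteq\HH^1(G_v,M)$. If $\rho_1,\rho_2$ are local lifts as above and $\rho_2\in\DD_v(C)$, then $\rho_1\in\DD_v(C)$ if and only if $[\rho_1-\rho_2]\in L_v\otimes I$ (see \cite[Sect. 2.2]{cht}). Since $p$ is odd, at an infinite place there is a unique deformation over each ring, and $\HH^1(G_v,M)=0$.

We write $\HH^1_\nr$ for unramified classes and $\langle\;,\;\rangle_v$ for the perfect local Tate pairing $\HH^1(G_v,M)\times\HH^1(G_v,M')\to k$. If $v\nmid p$ and $\rb$ is unramified at $v$, then the two groups $\HH^1_\nr$ annihilate each other exactly. Suppose $\LL=(L_v)_v$ is a family of subspaces $L_v\subseteq\HH^1(G_v,M)$ with $L_v=\HH^1_\nr(G_v,M)$ for almost all $v$. Let $\Sel(\LL)\subseteq\HH^1(G_F,M)$ (resp. $\Sel^\perp(\LL)\subseteq\HH^1(G_F,M')$) consist of the classes whose restriction to each $G_v$ lies in $L_v$ (resp. in $L_v^\perp$). Both spaces are finite dimensional. The following facts are due to Poitou, Tate, Greenberg and Wiles.

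\begin{prop}
\label{prop:duality}
{\rm \cite[Sects. VIII.6 and VIII.7]{nsw}}
\begin{enumerate}
\item[(i)] For $f\in\HH^1(G_F,M)$ and $\psi\in\HH^1(G_F,M')$, we have $\sum_v\langle f,\psi\rangle_v=0$.
\item[(ii)] An element $(z_v)$ of $\bigoplus_v\HH^1(G_v,M)/L_v$ comes from $\HH^1(G_F,M)$ if and only if $\sum_v\langle z_v,\psi\rangle_v=0$ for all $\psi\in\Sel^\perp(\LL)$. The same holds with the roles of $M$ and $M'$ exchanged.
\item[(iii)] The group of everywhere locally trivial classes in $\HH^2(G_F,M)$ is dual to the group of everywhere locally trivial classes in $\HH^1(G_F,M')$.
\item[(iv)] If $\HH^0(G_F,M)=\HH^0(G_F,M')=0$, then
$$\dim\Sel^\perp(\LL)-\dim\Sel(\LL)=\sum_v\left(\dim\HH^0(G_v,M)-\dim L_v\right).$$
\end{enumerate}
\end{prop}

We also use the solution of the inverse problem for abstract groups. In the next statement, no condition is placed on determinants.

\begin{prop}
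\label{prop:dor}
{\rm \cite[Thm. 1]{dor}}
For every $B$ in $\CC$, the inclusion $\SL_2(B)\subset\GL_2(B)$ is a universal deformation of the natural representation of $\SL_2(B)$ on $k^2$.
\end{prop}

Taking $B=k$, we see that $\HH^1(\SL_2(k),M)=0$. Recall also that $\SL_2(B)$ is a perfect group, and that $M$ is a simple $\FF_p[\SL_2(k)]$-module with endomorphism ring $k$.

\section{Nice primes and obstructions}
\label{s:nice}

The following assumptions are in force until the end of Section \ref{s:relations}.

\begin{hypo}
\label{hyp:main}
Let $k$ be a finite field of characteristic $p\ge5$ with $\#k>5$, and let $F$ be a number field with $[F(\mu_p):F]>2$. Suppose $\rb:G_F\to\GL_2(k)$ is continuous, has determinant $\chi\bmod p$, and has image containing $\SL_2(k)$. Let $S$ be a finite set of places containing the infinite places, the places above $p$, and the places at which $\rb$ is ramified. For each finite $v\in S$, let $\DD_v$ be a liftable local condition with tangent space $L_v$. For infinite $v$, put $L_v=0$.
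\end{hypo}

We define
\begin{equation}
\label{eq:delta}
\delta=\sum_{v\in S}\left(\dim\HH^0(G_v,M)-\dim L_v\right).
\end{equation}

\subsection{Deformations at nice primes}
\label{ss:local}

Let $q$ be a nice prime, and let $\sigma\in G_q$ be a Frobenius element. For a lift $\rho$ of $\rb|_{G_q}$ over $B$ and for $f\in\HH^1(G_q,M)$, define
$$a_q(\rho)=\tr\,\rho(\sigma)-1-\Nm q\;\in\mm_B,\qquad \alpha_q(f)=\tr\left(f(\sigma)\rb(\sigma)\right)\;\in k.$$
Whenever $[\rho_1-\rho_2]$ is defined, we have
\begin{equation}
\label{eq:alpha}
a_q(\rho_1)-a_q(\rho_2)=\alpha_q([\rho_1-\rho_2]).
\end{equation}
The following lemma goes back to \cite{ram99,ram02}.

\begin{lemma}
\label{lem:local}
The element $a_q(\rho)$ does not depend on $\sigma$, and the lifts with $a_q(\rho)=0$ form a liftable local condition $\DD_q$. Its tangent space is $L_q=\ker\alpha_q$. The space $\HH^1(G_q,M)$ has dimension $2$, the spaces $L_q$, $\HH^0(G_q,M)$, $\HH^1_\nr(G_q,M)$ and $\HH^1_\nr(G_q,M')$ have dimension $1$, and $\alpha_q$ is non-zero on $\HH^1_\nr(G_q,M)$.
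\end{lemma}

\begin{proof}
Write $q$ for $\Nm q$. Every lift $\rho$ is tamely ramified. Let $\tau$ generate the tame inertia group, so that $\sigma\tau\sigma^{-1}=\tau^q$. Since $q\not\equiv1\bmod p$, there is a basis in which $\rho(\sigma)=\mathrm{diag}(qu,u^{-1})$ with $u\in1+\mm_B$. We claim that in this basis
$$\rho(\tau)=\begin{pmatrix}1&z\\0&1\end{pmatrix}\qquad\mbox{with $z\in\mm_B$ and $(u^2-1)z=0$.}$$
Suppose $\rho(\tau)$ differs from an upper unipotent matrix by a matrix $(e_{ij})$ with entries in $\mm_B^m$. Modulo $\mm_B^{m+1}$, the tame relation gives $(1-q)e_{11}=(1-q)e_{22}=(q^{-1}-q)e_{21}=0$. Hence $\rho(\tau)$ is upper unipotent by induction on $m$, and the tame relation becomes $(u^2-1)z=0$.

It follows that $a_q(\rho)=(u-1)(q-u^{-1})$ for every choice of $\sigma$. This vanishes if and only if $u=1$, in which case $z$ is arbitrary. So $\DD_q$ is liftable. Over $k[\epsilon]/(\epsilon^2)$, the parameters $u-1$ and $z$ are coordinates on $\HH^1(G_q,M)$. The remaining statements follow, since $\sigma$ has the eigenvalues $q,1,q^{-1}$ on $M$ and $q^2,q,1$ on $M'$.
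\end{proof}

\begin{dfn}
\label{def:type}
Let $Q$ be a finite set of nice primes. A lift of $\rb$ is \emph{of type $Q$} if it is unramified outside $S\cup Q$ and satisfies $\DD_v$ for all finite $v\in S\cup Q$. We denote by $R_Q$ the ring that represents the deformations of type $Q$. We denote by $\Sel_Q$ and $\Sel_Q^\perp$ the Selmer groups of the family which consists of the $L_v$ for $v\in S\cup Q$ and of the unramified classes elsewhere.
\end{dfn}

The ring $R_Q$ exists, it is topologically generated over $W$ by traces, and $\Sel_Q$ is dual to its cotangent space (see \cite{maz} and \cite[Sect. 2.2]{cht}). By Proposition \ref{prop:duality}(iv) and Lemma \ref{lem:local},
\begin{equation}
\label{eq:euler}
\dim\Sel_Q^\perp=\dim\Sel_Q+\delta.
\end{equation}

\subsection{Images of lifts}
\label{ss:images}

We call a lift $\rho$ of $\rb$ over an Artinian ring $B$ \emph{full} if its traces generate $B$ as a $W$-algebra. A lift of type $Q$ is full if and only if the corresponding morphism $R_Q\to B$ is surjective.

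\begin{lemma}
\label{lem:full}
If $\rho$ is a full lift over $B$, then the image of $(\rho,\chi)$ is the group of all pairs $(g,x)\in\GL_2(B)\times\chi(G_F)$ such that $x$ maps to $\det g$ in $B$.
\end{lemma}

\begin{proof}
Since $\SL_2(B)$ is perfect, it is enough to show that $\rho(G_F)\supseteq\SL_2(B)$. We use induction on the length of $B$, the case $B=k$ being part of Hypothesis \ref{hyp:main}. Let $B\to B'$ be a small extension, and put $U=\rho(G_F)\cap\SL_2(B)$. By induction, and by taking commutators, $U$ maps onto $\SL_2(B')$. The kernel of this map is an $\FF_p[\SL_2(k)]$-submodule of $M$. If it is all of $M$, we are done.

Otherwise $U\cong\SL_2(B')$. By Proposition \ref{prop:dor}, after replacing $\rho$ by an equivalent lift we have $U=\iota(\SL_2(B'))$ for a section $\iota:B'\to B$ in $\CC$. Let $g\in\rho(G_F)$ have reduction $g'$. Then $g$ and $\iota(g')$ induce the same automorphism of $U$, so they differ by a scalar in $1+\mm_B$. They have the same determinant, because $\det g$ comes from $\ZZ_p$. Since $p$ is odd, $g=\iota(g')$. Hence all traces of $\rho$ lie in $\iota(B')$, which is a contradiction.
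\end{proof}

Because $[F(\mu_p):F]>2$, the group $\chi(G_F)$ contains a root of unity $t$ of order prime to $p$ with $t\ne\pm1$. We fix such a $t$. By Lemma \ref{lem:full}, the image of $(\rho,\chi)$ contains the central element $(t\cdot1,t^2)$. It acts trivially on $M$ and as the scalar $t^2\neq1$ on $M'$. In particular, $M$ and $M'$ are non-isomorphic simple $\FF_p[G_F]$-modules, each with endomorphism ring $k$. This has the following consequence.

\begin{lemma}
\label{lem:indep}
Let $K/F$ be a finite Galois extension with $G_K\subseteq\ker\rb$. Let $\xi_1,\ldots,\xi_m$ $($resp. $\psi_1,\ldots,\psi_{m'})$ be continuous $G_F$-equivariant homomorphisms from $G_K$ to $M$ $($resp. to $M')$ which are linearly independent over $k$. Then the resulting map $G_K\to M^m\oplus (M')^{m'}$ is surjective.
\end{lemma}

\begin{proof}
The image is a submodule of a semisimple $\FF_p[G_F]$-module. If it were a proper submodule, it would be killed by a non-zero map to $M$ or to $M'$. Such a map gives a $k$-linear relation among the $\xi_i$ or among the $\psi_i$.
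\end{proof}

\begin{lemma}
\label{lem:cheb}
Let $\rho$ be a full lift over $B$, let $c$ be such that $p^cB=0$, and let $a\in\mm_B$. Let $H\subset\HH^1(G_F,M')$ be a finite dimensional subspace, and let $\lambda:H\to k$ be linear. Let $K$ be the field cut out by $\rho$ and $\chi\bmod p^c$, and let $K_0$ be the extension of $K$ cut out by the classes in $H$. Then there are an element $\sigma_0\in G_F$ and a linear surjection $\pr:M'\to k$ with kernel $(\sigma_0-1)M'$ such that:
\begin{enumerate}
\item[(i)] We have $\pr\,\psi(\sigma_0)=\lambda(\psi)$ for all $\psi\in H$.
\item[(ii)] Suppose $q\notin S$ is unramified in $K_0$ and its Frobenius class in $\Gal(K_0/F)$ is that of $\sigma_0$. Then $q$ is nice, $a_q(\rho)=a$, and a class $\psi\in H$ is trivial on $G_q$ if and only if $\lambda(\psi)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Hensel's lemma there is $u\in1+\mm_B$ with $(u-1)(t-u^{-1})=a$. By Lemma \ref{lem:full} there is $\sigma_1\in G_F$ with $\chi(\sigma_1)=t$ and $\rho(\sigma_1)=\mathrm{diag}(tu,u^{-1})$. The space $M'/(\sigma_1-1)M'$ has dimension $1$, and we choose $\pr$ accordingly.

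The central element $(t\cdot1,t^2)$ shows that $\HH^1(\Gal(K/F),M')=0$, so restriction to $G_K$ is injective on $H$. Applying Lemma \ref{lem:indep} to a basis of $H$, we find $x\in G_K$ with $\pr\,\psi(x)=\lambda(\psi)-\pr\,\psi(\sigma_1)$ for all $\psi\in H$. Then $\sigma_0=x\sigma_1$ satisfies (i). Part (ii) follows, because evaluation at a Frobenius element $\sigma$ identifies $\HH^1_\nr(G_q,M')$ with $M'/(\sigma-1)M'$.
\end{proof}

By Chebotarev's theorem, the primes in part (ii) have positive density. In particular, no non-zero class in $\HH^1(G_F,M')$ is everywhere locally trivial. By Proposition \ref{prop:duality}(iii), the same is true for $\HH^2(G_F,M)$.

\subsection{Obstructions}
\label{ss:obstructions}

Let $C\to B$ be a surjection of Artinian rings in $\CC$ whose kernel $I$ is killed by $\mm_C$. Let $\rho$ be a lift of $\rb$ over $B$, and let $\LL=(L_v)$ be a family as in Section \ref{s:prelim}. Suppose that for each $v$ we are given a lift $\rho_v$ over $C$ which reduces to $\rho|_{G_v}$, and that almost all $\rho_v$ are unramified. We say a global lift $\tilde\rho$ of $\rho$ over $C$ is \emph{admissible at $v$} if $[\tilde\rho-\rho_v]\in L_v\otimes I$.

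\begin{lemma}
\label{lem:obstruction}
There is a linear map $o:\Sel^\perp(\LL)\to I$ with the following properties.
\begin{enumerate}
\item[(i)] For every lift $\tilde\rho$ of $\rho$ over $C$, we have $o(\psi)=\sum_v\langle[\tilde\rho-\rho_v],\psi\rangle_v$.
\item[(ii)] Let $T$ be a finite set of places. There is a lift of $\rho$ over $C$ which is admissible at all $v\notin T$ if and only if $o(\psi)=0$ for every $\psi\in\Sel^\perp(\LL)$ that is trivial at all $v\in T$.
\item[(iii)] If $C$ is replaced by $C/I_0$ for a subspace $I_0\subseteq I$, then $o$ is replaced by its composition with $I\to I/I_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The obstruction to the existence of $\tilde\rho$ lies in $\HH^2(G_F,M)\otimes I$. It is everywhere locally trivial, and hence zero. Define $o$ by the formula in (i). This is independent of $\tilde\rho$ by Proposition \ref{prop:duality}(i), and (iii) follows. For (ii), apply Proposition \ref{prop:duality}(ii) to the classes $[\tilde\rho-\rho_v]$, after replacing $L_v$ by $\HH^1(G_v,M)$ for $v\in T$.
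\end{proof}

Suppose $\rho$ is of type $Q$. By liftability we can choose $\rho_v\in\DD_v(C)$ for finite $v\in S\cup Q$, and we choose $\rho_v$ unramified for $v\notin S\cup Q$. We obtain a map $o_Q:\Sel_Q^\perp\to I$. It vanishes if and only if $\rho$ has a lift of type $Q$ over $C$.

\begin{lemma}
\label{lem:present}
Let $r=\dim\Sel_Q$, and let $P_r\to R_Q$ be a surjection. Then its kernel $J$ is contained in $pP_r+\mm^2$ and is generated by $r+\delta$ elements.
\end{lemma}

\begin{proof}
The surjection is bijective on cotangent spaces, which gives the first statement. By the Artin--Rees lemma, there is $n\ge2$ with $J\cap\mm^n\subseteq\mm J$. Put $B=P_r/(J+\mm^n)$ and $C=P_r/(\mm J+\mm^n)$, so that $I\cong J/\mm J$. Let $\rho$ be the reduction to $B$ of a universal lift. Suppose $o_Q$ is not surjective. Then $\rho$ has a lift of type $Q$ over a quotient $C'$ of $C$ which is a small extension of $B$. The morphism $R_Q\to C'$ is surjective on cotangent spaces, and it factors through $B$ since $\mm_{C'}^n=0$. This is impossible, as $C'$ has greater length than $B$. Hence $\dim J/\mm J\le\dim\Sel_Q^\perp=r+\delta$.
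\end{proof}

\begin{lemma}
\label{lem:unram}
Let $q\notin Q$ be a nice prime, and suppose $\phi\in\Sel_Q^\perp$ is non-trivial on $G_q$.
\begin{enumerate}
\item[(i)] We have $\Sel_{Q\cup\{q\}}\subseteq\Sel_Q$.
\item[(ii)] Suppose $\rho$ is of type $Q$ and $o_Q(\phi)=0$. Then every lift of $\rho$ over $C$ of type $Q\cup\{q\}$ is unramified at $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:local}, the restriction of $\phi$ spans $\HH^1_\nr(G_q,M')$. Hence a class in $\HH^1(G_q,M)$ that pairs trivially with $\phi$ is unramified. If $f\in\Sel_{Q\cup\{q\}}$, then $\langle f,\phi\rangle_v=0$ for all $v\ne q$, and so also for $v=q$. This proves (i). If $\tilde\rho$ is a lift as in (ii), then it is admissible at all $v\ne q$. Therefore $\langle[\tilde\rho-\rho_q],\phi\rangle_q=o_Q(\phi)=0$. Since $\rho_q$ is unramified, so is $\tilde\rho|_{G_q}$.
\end{proof}

\section{Lifts over Artinian rings}
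\label{s:lifts}

The idea of the next proof, which is to use two primes at a time and to find them by a density argument, is due to Khare, Larsen and Ramakrishna \cite{klr1,klr2}. We give the details, since we need the result for all $F$ and all local conditions allowed by Hypothesis \ref{hyp:main}.

\begin{thm}
\label{thm:lifts}
Assume Hypothesis $\ref{hyp:main}$. Let $Q_0$ be a finite set of nice primes, and let $C$ be an Artinian ring in $\CC$. Then there are a finite set $Q\supseteq Q_0$ of nice primes and a full lift of type $Q$ over $C$.
\end{thm}

\begin{proof}
For $C=k$ we take $\rb$ itself. By induction, we may suppose that $C\to B$ is a small extension with kernel $I=k\epsilon$, and that $\rho$ is a full lift over $B$ of type $Q_1\supseteq Q_0$. We identify $I$ with $k$.

By Lemma \ref{lem:cheb}, there is a nice prime $v_0\notin Q_1$ with $a_{v_0}(\rho)=0$. Let $\Sigma$ be a finite set of places containing $S\cup Q_1\cup\{v_0\}$. For this proof only, let $\LL$ be the family which is zero at all $v\in\Sigma$ and consists of the unramified classes elsewhere. Since $\SL_2(k)$ has index prime to $p$ in $\rb(G_F)$, we have $\HH^1(\rb(G_F),M)=0$. So a non-zero class in $\Sel(\LL)$ is non-zero on $\ker\rb$, and by Chebotarev's theorem it is non-trivial at some prime. After enlarging $\Sigma$, we may therefore assume that
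\begin{equation}
\label{eq:selzero}
\Sel(\LL)=0.
\end{equation}
The space $H=\Sel^\perp(\LL)$ consists of all classes in $\HH^1(G_F,M')$ that are unramified outside $\Sigma$.

Choose local lifts $\rho_v$ of $\rho$ over $C$ which satisfy $\DD_v$ for finite $v\in S\cup Q_1$ and are unramified for $v\notin S\cup Q_1$. By $(\ref{eq:alpha})$ and Lemma \ref{lem:local}, we can arrange that $a_{v_0}(\rho_{v_0})=\epsilon$. Any lift of $\rho$ which is admissible at $v_0$ is then full, because the algebra generated by its traces maps onto $B$ and contains $\epsilon$. Let $o:H\to k$ be the map from Lemma \ref{lem:obstruction}. If $o=0$, there is a lift which is admissible everywhere, and we can take $Q=Q_1$.

Suppose $o\ne0$. Choose $c$ with $p^cC=0$, and apply Lemma \ref{lem:cheb} to $\rho$ and $H$ with $a=0$ and $\lambda=o$. We obtain $K_0$, $\sigma_0$ and $\pr$. The field $K_0$ is unramified outside $\Sigma$. Let $X$ be the set of primes outside $\Sigma$ whose Frobenius class in $\Gal(K_0/F)$ is that of $\sigma_0$.

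Let $q\in X$. By Lemma \ref{lem:obstruction}(ii), there is a lift $\rho^q$ of $\rho$ over $C$ which is admissible at all $v\ne q$, and we fix one. It is ramified at $q$ because $o\ne0$. Put
$$h(q)=a_q(\rho^q)\in I=k.$$
For a class $\psi\in\HH^1(G_F,M')$ that is unramified at $q$, put $\lambda_q(\psi)=\langle[\rho^q-\rho_q],\psi\rangle_q$. By Lemma \ref{lem:obstruction}(i), $\lambda_q$ agrees with $o$ on $H$. Let $\sigma$ be a Frobenius element at $q$ with the same image as $\sigma_0$ in $\Gal(K_0/F)$. Then
\begin{equation}
\label{eq:lambda}
\lambda_q(\psi)=\pr\,\psi(\sigma)\qquad\mbox{for all $\psi$ unramified at $q$.}
\end{equation}
Indeed, both sides factor through the line $\HH^1_\nr(G_q,M')$, and both restrict to the non-zero map $o$ on $H$.

\medskip

\noindent\textit{Claim $1$.} For $q\in X$ there is a class $\phi_q\in\HH^1(G_F,M')$, unramified outside $\Sigma\cup\{q\}$ and ramified at $q$, such that $\langle f,\phi_q\rangle_q=\alpha_q(f)$ for all $f\in\HH^1(G_q,M)$.

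\medskip

\noindent\textit{Proof of Claim $1$.} Suppose $f\in\HH^1(G_F,M)$ is trivial at all $v\in\Sigma$ and unramified outside $\Sigma\cup\{q\}$. By Proposition \ref{prop:duality}(i), $\langle f,\psi\rangle_q=0$ for all $\psi\in H$. Since $H$ maps onto $\HH^1_\nr(G_q,M')$, the class $f$ is unramified at $q$, and so $f=0$ by $(\ref{eq:selzero})$. Proposition \ref{prop:duality}(ii), applied to $M'$, now shows that every class in $\HH^1(G_q,M')$ is the restriction of a global class which is unramified outside $\Sigma\cup\{q\}$. We apply this to the local class that represents $\alpha_q$. That class is ramified, because $\alpha_q$ is non-zero on $\HH^1_\nr(G_q,M)$.

\medskip

\noindent\textit{Claim $2$.} If $q,q'\in X$ are distinct, then $a_q(\rho^{q'})=h(q)-\lambda_{q'}(\phi_q)$.

\medskip

\noindent\textit{Proof of Claim $2$.} The class $f=[\rho^{q'}-\rho^q]$ is trivial at all $v\in\Sigma$ and unramified outside $\Sigma\cup\{q,q'\}$. Hence $\langle f,\phi_q\rangle_q+\langle f,\phi_q\rangle_{q'}=0$. By Claim 1 and $(\ref{eq:alpha})$, the first term is $a_q(\rho^{q'})-h(q)$. The second term is $\lambda_{q'}(\phi_q)$, since $\rho^q$ and $\phi_q$ are unramified at $q'$.

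\medskip

\noindent\textit{Claim $3$.} There are $h\in k$ and distinct primes $q,q'\in X$ such that
$$h(q)=h(q')=h,\qquad a_{q'}(\rho^q)=-h,\qquad\lambda_{q'}(\phi_q)=2h.$$

\noindent\textit{Proof of Claim $3$.} The set $X$ has a positive density $d$. Since $k$ is finite, there is $h\in k$ such that $X_h=\{q\in X\;|\;h(q)=h\}$ has positive upper density. Choose $m$ such that $d\,(1-(\#k)^{-2})^m$ is less than this upper density, and choose distinct $q_1,\ldots,q_m\in X_h$.

On $G_{K_0}$ we can write $\rho^{q_i}=1+\epsilon\,\xi_i$ for an equivariant homomorphism $\xi_i:G_{K_0}\to M$. The inertia groups at $q_i$ lie in $G_{K_0}$. On them, $\xi_i$ and $\phi_{q_i}$ are non-zero, whereas $\xi_j$ and $\phi_{q_j}$ vanish for $j\ne i$. By Lemma \ref{lem:indep}, the $\xi_i$ and $\phi_{q_i}$ together define a surjection $G_{K_0}\to M^m\oplus(M')^m$. Its kernel cuts out a Galois extension $K_1$ of $F$.

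For $\sigma=x\sigma_0$ with $x\in G_{K_0}$, consider the $m$ pairs
\begin{equation}
\label{eq:pairs}
\left(\tr\,\rho^{q_i}(\sigma)-1-\chi(\sigma),\;\;\pr\,\phi_{q_i}(\sigma)\right)\in k^2.
\end{equation}
The pair $(\ref{eq:pairs})$ differs from its value at $\sigma_0$ by $(\tr(\xi_i(x)\rb(\sigma_0)),\pr\,\phi_{q_i}(x))$. Since $\rb(\sigma_0)$ is not a scalar, the $m$ pairs are uniformly distributed in $k^{2m}$ as $x$ runs through $\Gal(K_1/K_0)$. Call $\sigma$ good if one of its pairs equals $(-h,2h)$. The proportion of $\sigma$ that are not good is $(1-(\#k)^{-2})^m$. By Chebotarev's theorem, the primes in $X$ that have no good Frobenius element have density at most $d\,(1-(\#k)^{-2})^m$. Hence some $q'\in X_h$, different from all $q_i$, has a good Frobenius element. In view of $(\ref{eq:lambda})$, this proves Claim 3 with $q=q_i$ for a suitable $i$.

\medskip

Let $q,q'$ be as in Claim 3. Write $\rho^{q'}=(1+f)\rho^q$, and define $\tilde\rho=(1+\frac12f)\rho^q$. This lift is admissible at all places other than $q$ and $q'$. By $(\ref{eq:alpha})$ and Claims 2 and 3,
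$$2a_q(\tilde\rho)=h+(h-2h)=0\qquad\mbox{and}\qquad 2a_{q'}(\tilde\rho)=-h+h=0.$$
Therefore $\tilde\rho$ is a full lift of type $Q_1\cup\{q,q'\}$.
\end{proof}

\section{Universal deformation rings with prescribed relations}
\label{s:relations}

In this section, we prove Theorem \ref{thm:main}. Fix $r$, $s=r+\delta$, $f_1,\ldots,f_s$, $Q_0$ and $n\ge2$ as in its statement, and write $P=P_r$. For $0\le j\le s$, put
$$J_j=(f_1,\ldots,f_j)+\mm^n\qquad\mbox{and}\qquad B_j=P/J_j.$$
Since $J_j\subseteq pP+\mm^2$, the cotangent space of each $B_j$ has dimension $r$. We say $Q$ \emph{realizes} $B_j$ if there is a surjection $\theta:P\to R_Q$ with $\ker\theta+\mm^n=J_j$. In this case
\begin{equation}
\label{eq:dims}
\dim\Sel_Q=r\qquad\mbox{and}\qquad\dim\Sel_Q^\perp=s.
\end{equation}

\subsection{A deformation ring with no relations of small order}
\label{ss:free}

The first step is Ramakrishna's argument for removing classes from a Selmer group \cite{ram02}, carried out so that a given lift is preserved.

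\begin{prop}
\label{prop:free}
There is a finite set $Q\supseteq Q_0$ of nice primes which realizes $B_0$.
\end{prop}

\begin{proof}
By Theorem \ref{thm:lifts}, there is a full lift $\rho$ over $B_0$ of some type $Q\supseteq Q_0$. Choose $Q$ such that $\dim\Sel_Q$ is minimal. The surjection $R_Q\to B_0$ embeds the $r$-dimensional tangent space of $B_0$ into $\Sel_Q$.

Suppose some $f\in\Sel_Q$ does not lie in this subspace. Then $\rho$ and $f$ together define a full lift $\rho'$ of type $Q$ over $B_0\times_kk[\epsilon]/(\epsilon^2)$. Moreover, $\dim\Sel_Q^\perp>r+\delta\ge0$ by $(\ref{eq:euler})$, so there is a non-zero $\phi\in\Sel_Q^\perp$. By Lemma \ref{lem:cheb}, there is a nice prime $q\notin Q$ such that $a_q(\rho')=(0,\epsilon)$ and $\phi$ is non-trivial on $G_q$. Then $\rho$ is of type $Q\cup\{q\}$. By Lemma \ref{lem:unram}(i), we have $\Sel_{Q\cup\{q\}}\subseteq\Sel_Q$. The inclusion is strict because $\alpha_q(f)=1$. This contradicts the choice of $Q$.

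Hence $\dim\Sel_Q=r$. Any lift $\theta:P\to R_Q$ of the map $P\to B_0$ is then surjective, and its kernel lies in $\mm^n=J_0$.
\end{proof}

\subsection{Adding one relation}
\label{ss:onerelation}

\begin{prop}
\label{prop:relation}
Let $0\le j<s$, and suppose $Q$ realizes $B_j$. Then there is a nice prime $q\notin Q$ such that $Q\cup\{q\}$ realizes $B_{j+1}$.
\end{prop}

\begin{proof}
We identify $R_Q/\mm_{R_Q}^n$ with $B_j$. Let $\rho_j$ be the reduction to $B_j$ of a universal lift of type $Q$, and let $\rho$ be its reduction to $B_{j+1}$. Put
$$C=P/(\mm J_{j+1}+\mm^n)\qquad\mbox{and}\qquad I=J_{j+1}/(\mm J_{j+1}+\mm^n).$$
Let $o_Q:\Sel_Q^\perp\to I$ be the obstruction to lifting $\rho$ from $B_{j+1}$ to $C$.

\medskip

\noindent\textit{Claim $1$.} There is a non-zero $\phi\in\Sel_Q^\perp$ with $o_Q(\phi)=0$.

\medskip

\noindent\textit{Proof of Claim $1$.} Let $I_0\subseteq I$ be spanned by the images of $f_1,\ldots,f_j$. The ring $C/I_0$ is a quotient of $B_j$, so $\rho$ has a lift of type $Q$ over it. By Lemma \ref{lem:obstruction}, the image of $o_Q$ lies in $I_0$. Claim 1 follows, since $\dim I_0\le j<s=\dim\Sel_Q^\perp$ by $(\ref{eq:dims})$.

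\medskip

The lift $\rho_j$ is full. By Lemma \ref{lem:cheb}, there is a nice prime $q\notin Q$ such that $\phi$ is non-trivial on $G_q$ and
\begin{equation}
\label{eq:choice}
a_q(\rho_j)=f_{j+1}\qquad\mbox{in $B_j$.}
\end{equation}
Put $Q'=Q\cup\{q\}$. By $(\ref{eq:choice})$, $\rho$ is of type $Q'$, so it defines a surjection $R_{Q'}\to B_{j+1}$. By Lemma \ref{lem:unram}(i), $\dim\Sel_{Q'}\le r$. Therefore the map $P\to B_{j+1}$ lifts to a surjection $\theta':P\to R_{Q'}$. Put $J'=\ker\theta'+\mm^n$, so that $J'\subseteq J_{j+1}$.

\medskip

\noindent\textit{Claim $2$.} We have $J'=J_{j+1}$.

\medskip

\noindent\textit{Proof of Claim $2$.} If not, there is an ideal $J''$ with $J'\subseteq J''\subset J_{j+1}$ and $J_{j+1}/J''\cong k$. The ring $C''=P/J''$ is a small extension of $B_{j+1}$, and it is a quotient of both $C$ and $R_{Q'}$. Hence $\rho$ has a full lift $\rho''$ of type $Q'$ over $C''$. By Claim 1 and Lemmas \ref{lem:obstruction}(iii) and \ref{lem:unram}(ii), $\rho''$ is unramified at $q$.

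So $\rho''$ is of type $Q$, and it defines a surjection $R_Q\to C''$. Since $\mm_{C''}^n=0$, this factors through $B_j$. By $(\ref{eq:choice})$, the resulting surjection $B_j\to C''$ sends $f_{j+1}$ to $a_q(\rho'')$, which is zero because $\rho''$ is of type $Q'$. Thus $C''$ is a quotient of $B_j/(f_{j+1})=B_{j+1}$. This is impossible, because $C''$ has greater length than $B_{j+1}$.

\medskip

Claim 2 says that $Q'$ realizes $B_{j+1}$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:main}$]
By Propositions \ref{prop:free} and \ref{prop:relation}, some $Q\supseteq Q_0$ realizes $B_s$. Let $\theta:P\to R_Q$ be the corresponding surjection. By Lemma \ref{lem:present}, $\ker\theta$ is generated by $s$ elements $g_1',\ldots,g_s'$. The tuples $(g_i')$ and $(f_i)$ define two surjections $P^s\to J_s/\mm^n$. Over a local ring, two surjections from a free module of finite rank onto the same module differ by an automorphism of the free module. Applying this automorphism to $(g_i')$, we obtain generators $g_i$ of $\ker\theta$ with $g_i\equiv f_i\bmod\mm^n$. This proves part (i). Part (ii) follows from part (i) and Lemma \ref{lem:determined}, on taking $n$ large.
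\end{proof}

\section{Hecke algebras}
\label{s:hecke}

In this section, we prove Theorem \ref{thm:hecke} and its consequences. Let $\rb$ and $N_0$ be as in Theorem \ref{thm:hecke}, and let $S$ consist of $\infty$, $p$ and the primes dividing $N_0$. Let $\DD_p$ be the finite flat condition. For $\ell\mid N_0$, let $\DD_\ell$ be the minimal condition, which says that inertia acts unipotently. These conditions are liftable, and
\begin{equation}
\label{eq:localdims}
\dim L_p=\dim\HH^0(G_p,M)+1,\qquad\dim L_\ell=\dim\HH^0(G_\ell,M).
\end{equation}
See \cite{ram93} and \cite[Sects. 2.4.1 and 2.4.4]{cht}. The conditions in \cite{cht} allow unramified twists, and since $p$ is odd, fixing the determinant removes one variable. As $\rb$ is odd, $\dim\HH^0(G_\infty,M)=1$. Hence Hypothesis \ref{hyp:main} holds with $\delta=0$.

The next result is known (compare \cite{kh}). We recall how it follows from the work of Wiles and Taylor.

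\begin{prop}
\label{prop:RT}
For every finite set $Q$ of nice primes, $R_Q\cong\TT(N_Q,\rb)$. This ring is a reduced complete intersection which is finite and flat over $W$.
\end{prop}

\begin{proof}
Let $\widetilde R_Q$ be defined like $R_Q$, but with no condition at the primes in $Q$. Then $R_Q$ is the quotient of $\widetilde R_Q$ by the elements $a_q(\rho^{\mathrm{univ}})$ for $q\in Q$. By \cite{wiles,tw}, in the form given in \cite[Thm. 3.42]{ddt}, $\widetilde R_Q$ is the $W$-algebra generated by the Hecke eigenvalues of a finite set of newforms. These are the newforms of weight two, trivial character and level prime to $p$ whose Galois representations give points of $\widetilde R_Q$. In particular, $R_Q$ is finite over $W$ and $R_Q[1/p]$ is reduced.

By Lemma \ref{lem:present}, $R_Q=P_r/(g_1,\ldots,g_r)$ for some $r$. Since $R_Q/pR_Q$ is finite, $g_1,\ldots,g_r,p$ is a regular sequence in $P_r$. So $R_Q$ is a flat complete intersection, and it is reduced. It therefore embeds into the product of its $\overline{\ZZ}_p$-valued points. It is generated by the traces of $\Frob_\ell$ for $\ell\nmid N_Qp$.

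It remains to identify the points. We use the local description of the representation $\rho_g$ attached to a newform $g$ (see \cite[Thm. 3.1]{ddt}). Suppose $\rho_g$ gives a point of $R_Q$. If $\rho_g$ were unramified at some $q\in Q$, then $a_q(g)=1+q$, contrary to the bound $|a_q(g)|\le2\sqrt q$. Thus inertia acts unipotently and non-trivially at each prime dividing $N_Q$, and $g$ has level $N_Q$. Conversely, let $g$ be a newform on $\Gamma_0(N_Q)$ which gives rise to $\rb$. Then $\rho_g$ is finite flat at $p$ and unipotent on inertia at the primes dividing $N_Q$. For $q\in Q$, the trace of a Frobenius element at $q$ is $\pm(1+q)$. The sign is $+$, because $\tr\,\rb(\Frob_q)=1+q\ne0$ in $k$. So $\rho_g$ gives a point of $R_Q$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:hecke}$]
Clearly (ii) implies (i), and (i) implies (iii) by Proposition \ref{prop:RT}. Suppose (iii) holds, and let $r$ be the dimension of the cotangent space of $A$. Since $A$ is a complete intersection of Krull dimension $1$, we have $A\cong P_r/(f_1,\ldots,f_r)$ with $f_i\in pP_r+\mm^2$. The non-maximal primes of $A$ are the points of $A[1/p]$. This algebra is finite and reduced over a field of characteristic zero, so it is \'etale. Hence the Jacobian matrix is invertible at these primes. By Theorem \ref{thm:main}(ii), every finite set $Q_0$ of nice primes is contained in a set $Q$ with $R_Q\cong A$. Since there are infinitely many nice primes, (ii) follows from Proposition \ref{prop:RT}.
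\end{proof}

Consider the elliptic curves $y^2+y=x^3-x$ and $y^2+y=x^3+x^2$, which have discriminants $37$ and $-43$. By \cite[Sect. 5.5]{serre}, their mod $p$ representations are surjective for every $p$. Given $p\ge7$, let $E$ be one of these curves whose conductor $\ell$ is not $p$. Then $\rb=E[p]$ satisfies the assumptions of Theorem \ref{thm:hecke} with $N_0=\ell$.

\begin{proof}[Proof of Corollary $\ref{cor:hecke}$]
Part (i) is Theorem \ref{thm:hecke} for $\rb=E[p]$. For part (ii), write the given algebra as $\QQ_p[\vartheta]$ with $\vartheta$ topologically nilpotent, and apply part (i) to $\ZZ_p[\vartheta]$.

For part (iii), let $A'$ be the given ring, and choose algebra generators $\vartheta_1,\ldots,\vartheta_r\in\mm_{A'}$. The minimal polynomial $\mu_i$ of $\vartheta_i$ over $\QQ_p$ is separable, and its non-leading coefficients lie in $p\ZZ_p$. So $A=P_r/(\mu_1(x_1),\ldots,\mu_r(x_r))$ satisfies the assumptions of part (i), and it maps onto $A'$. Write $A\cong\TT(N,\rb)$. Since $A'$ is reduced and flat, it is the image of $A$ in the product of those $\overline{\ZZ}_p$-valued points of $A$ that factor through $A'$. These points form the required set of newforms.
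\end{proof}

\begin{proof}[Proof of Corollary $\ref{cor:finite}$]
Let $E$ and $\ell$ be as above. The field $F\cap\QQ(E[p])$ is unramified at all finite primes, so it is $\QQ$. Hence $\rb(G_F)=\GL_2(\FF_p)$, and Hypothesis \ref{hyp:main} holds. Let $r_1$ be the number of real places of $F$. A real (resp. complex) place contributes $1$ (resp. $3$) to $\delta$. By $(\ref{eq:localdims})$, each place above $p$ contributes $-1$ and each place above $\ell$ contributes $0$. Thus
$$\delta=r_1+3r_2-(r_1+2r_2)=r_2.$$
The stated condition is therefore necessary by Lemma \ref{lem:present}.

Conversely, suppose $A$ is finite and is a quotient of $P_r$ by $r+r_2$ elements. If one of these does not lie in $pP_r+\mm^2$, we can take it to be a variable, and remove one variable and one relation. So we may assume that all of them lie in $pP_r+\mm^2$. As $A$ has no non-maximal primes, Theorem \ref{thm:main}(ii) applies. For the last statement, note that some relations may be zero, and that by weak approximation there are fields $F$ with $r_2$ arbitrarily large in which $p$ and $\ell$ split completely.
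\end{proof}

\begin{rem}
\label{rem:further}
Let $F=\QQ$, and suppose $\HH^2(G_p,M)=0$. Then we may also impose no condition at $p$, which gives $\delta=-2$. Theorem \ref{thm:main}(ii) then realizes every complete intersection in $\CC$ of Krull dimension $3$ which is smooth over $W$ away from its closed point.

For rings that do not satisfy the rank condition of Theorem \ref{thm:main}(ii), we only obtain approximations to arbitrary order. In general no more is possible, since there are only countably many rings $R_Q$. We also do not prove that the rings in Corollary \ref{cor:finite} are Hecke algebras. For $r_2>0$, this would require a modularity theorem for torsion classes of the kind studied in \cite{cg}.
\end{rem}

\section{Background: Finite determinacy}
\label{s:background}

Let $P=P_r$, and regard $f=(f_1,\ldots,f_s)$ as an element of $\mm P^s$. Let $\partial f$ be its $s\times r$ Jacobian matrix, and put
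$$T(f)=\partial f\cdot P^r+(f_1,\ldots,f_s)P^s\;\subseteq\;P^s.$$
The following lemma is a standard form of Newton's method (compare \cite{cs}).

\begin{lemma}
\label{lem:determined}
Suppose $\partial f$ has rank $s$ at every non-maximal prime ideal of the ring $P/(f_1,\ldots,f_s)$. Then there is an integer $n_0$ such that $P/(g_1,\ldots,g_s)\cong P/(f_1,\ldots,f_s)$ in $\CC$ whenever $g\equiv f\bmod\mm^{n_0}$.
\end{lemma}

\begin{proof}
By assumption, $P^s/T(f)$ is supported at $\mm$. Hence $\mm^eP^s\subseteq T(f)$ for some $e$. Put $n_0=2e+2$, and suppose $g\equiv f\bmod\mm^n$ with $n\ge n_0$. Then
$$g-f=\partial f\cdot y+Uf$$
for a vector $y\in P^r$ and an $s\times s$ matrix $U$, both with entries in $\mm^{n-e}$. Since $n-e\ge2$, the substitution $x\mapsto x+y$ is an automorphism of $P$, and $1+U$ is invertible. By Taylor's formula,
$$f^{(1)}=(1+U)\,f(x+y)\equiv g\mod\mm^{2(n-e)},$$
and $2(n-e)\ge n+2$. By the chain rule, $T(f^{(1)})$ is obtained from $T(f)$ by applying the substitution and multiplying by $1+U$. So it again contains $\mm^eP^s$, and we can repeat the construction with $f^{(1)}$ in place of $f$. The composites of the substitutions converge to an automorphism $\gamma$ of $P$, and the accompanying matrices converge to an invertible matrix $V$. In the limit $g=V\gamma(f)$, which proves the lemma.
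\end{proof}

\end{document}
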